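\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.03in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\Pp}{\mathcal P_2}
\newcommand{\Pb}{\mathcal P_b}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Dom}{\mathrm D(\Ent)}
\newcommand{\Def}{\operatorname{Def}}
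\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{spt}}
\newcommand{\dist}{\mathsf d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\BCD}{\mathrm{BCD}}

\title{\bfseries Singular Wasserstein Interpolation and\\
Stable Classes of Essentially Non-Branching Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a dichotomy for $\CD(K,\infty)$ spaces. Either the entropy is
$K$-convex along every Wasserstein geodesic, and the space is essentially
non-branching, or two measures with bounded densities have a purely singular
intermediate point. No dimension bound, local compactness, or condition on the
Cheeger energy is assumed.

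It follows that any a priori bound on the entropy of three-point Wasserstein
barycenters, however large, defines a stable class of essentially non-branching
$\CD(K,\infty)$ spaces. These classes contain the $\RCD(K,\infty)$ spaces, and
every complete reversible Finsler manifold with $\mathrm{Ric}_\infty\ge K$
belongs to one of them. This answers a question from Ambrosio's 2018 ICM survey.
For CD spaces it also removes the smallness assumption from the non-branching
theorem of Han and Liu. The same method gives unique optimal maps between
absolutely continuous measures on every infinitesimally strictly convex
$\CD(K,\infty)$ space.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background and motivation.}

The condition $\CD(K,\infty)$ of Lott--Villani and Sturm
\cite{LottVillani,Sturm} asks for convexity of the entropy along at least one
Wasserstein geodesic between each pair of measures. This makes it stable under
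limits. It also admits spaces with heavy branching, such as
$(\R^2,\|\cdot\|_\infty)$ and the examples in \cite{MagnaboscoExample}.
Much of the finer theory, including optimal maps
\cite{GigliMaps,CavallettiMondino,Kell} and globalization
\cite{CavallettiMilman}, was therefore developed under a non-branching
hypothesis. Rajala and Sturm \cite{RajalaSturm} introduced essential
non-branching and deduced it from the strong CD condition, which asks for
convexity along every geodesic.

Neither of these two properties passes to limits. The condition
$\RCD(K,\infty)$ of Ambrosio, Gigli, and Savar\'e \cite{AGSRCD,AGMR} is stable
and implies both, but it excludes non-Riemannian Finsler manifolds. Ambrosio
asked whether there is a larger stable class of essentially non-branching spaces,
which would include Finsler spaces \cite[Section~9]{AmbrosioICM}.
Magnabosco obtained a stability result for a weaker non-branching property under
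additional metric assumptions \cite{MagnaboscoStability}.

The closest earlier work is that of Han and Liu \cite{HanLiu}. Building on
\cite{HanLiuZhu}, they consider the condition $\BCD_\delta(K,\infty)$, which is
Jensen's inequality for the entropy at Wasserstein barycenters with an additive
error $\delta$. They show that it is stable for proper spaces and that it implies
essential non-branching when $\delta<\frac12\log2$. Their non-Riemannian examples
are Minkowski spaces with a small log-determinant defect. They leave open the
range of admissible $\delta$, and they discuss the problem of including general
Finsler manifolds.

Their threshold arises because a single branching saves only $\log2$ of entropy.
We show that in a CD space branching never occurs just once. It can be repeated
at infinitely many scales, and the result is a singular measure. Thus, for CD
spaces, the size of the error plays no role.

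\subsection*{Setting and conventions}

A metric measure space $(X,\dist,\mm)$ is complete and separable, and $\mm$ is a
Borel measure of full support that is finite on bounded sets. We do not assume
that $X$ is locally compact or geodesic. Absolute continuity and singularity
refer to $\mm$. Let $\Pp(X)$ be the quadratic Wasserstein space, and let $\Pb(X)$
consist of the probability measures with bounded support and bounded density.
Put $\Ent(\rho\mm)=\int\rho\log\rho\d\mm$, and $\Ent(\mu)=+\infty$ if
$\mu\not\ll\mm$. The measures in $\Pp(X)$ with finite entropy form the set $\Dom$.
We write $K^-=\max\{-K,0\}$, and $\|\cdot\|$ for the total variation norm.

\paragraph{Curvature conditions.}
For $0<t<1$ and $W=W_2(\mu_0,\mu_1)$, the set of \emph{intermediate points} is
\[
 \cI_t(\mu_0,\mu_1):=\{\nu\in\Pp(X):W_2(\mu_0,\nu)=tW,\ W_2(\nu,\mu_1)=(1-t)W\}.
\]
For $\mu_0,\mu_1\in\Dom$, consider the inequality
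\begin{equation}\label{eq:cd}
 \Ent(\nu)\le E_t(\mu_0,\mu_1):=(1-t)\Ent(\mu_0)+t\Ent(\mu_1)-\frac K2t(1-t)W^2 .
\end{equation}
A \emph{CD geodesic} is a $W_2$-geodesic $(\mu_t)$ such that $\nu=\mu_t$
satisfies \eqref{eq:cd} for all $t$. The space is $\CD(K,\infty)$ if every pair
in $\Dom$ is joined by a CD geodesic. It is \emph{strong} $\CD(K,\infty)$ if, in
addition, \eqref{eq:cd} holds for all $t$ and all $\nu\in\cI_t(\mu_0,\mu_1)$.
On a geodesic space this is the usual strong condition.

\paragraph{Plans.}
An \emph{optimal plan} is a probability measure $\pi$ on constant-speed geodesics
$\gamma:[0,1]\to X$ such that $(e_0,e_1)_\#\pi$ is an optimal coupling, where
$e_r(\gamma)=\gamma_r$. Every $W_2$-geodesic has the form $((e_r)_\#\pi)_r$ for
such a plan \cite{Lisini}. We call $\pi$ \emph{regular} if $(e_r)_\#\pi\ll\mm$
for every $r\in[0,1]$. A set of geodesics is non-branching if two of its members
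cannot agree on a nontrivial initial interval without being equal. The space is
\emph{essentially non-branching} if every optimal plan between absolutely
continuous measures in $\Pp(X)$ is concentrated on such a set.

\paragraph{Convergence.}
Pointed spaces $(X_n,\dist_n,\mm_n,o_n)$ converge to $(X,\dist,\mm,o)$ in the
pointed measured Gromov (pmG) sense if, after isometric embedding into one
complete separable space $Z$, we have $o_n\to o$ and
$\int f\d\mm_n\to\int f\d\mm$ for every bounded continuous $f$ with bounded
support. This includes pointed measured Gromov--Hausdorff convergence, and it
preserves $\CD(K,\infty)$ \cite[Theorem~4.9]{GMS}.

\subsection*{Main results}

The first theorem shows that singular interpolation is the only obstruction to
the strong CD condition.

\begin{maintheorem}\label{thm:A}
Let $(X,\dist,\mm)$ be a $\CD(K,\infty)$ space. Exactly one of the following
holds.
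\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item The space is strong $\CD(K,\infty)$ and essentially non-branching. Any two
absolutely continuous measures in $\Pp(X)$ are joined by a unique optimal plan,
which is regular and induced by a map.
\item There are $\mu_0,\mu_1\in\Pb(X)$, $t\in(0,1)$, and
$\nu\in\cI_t(\mu_0,\mu_1)$ such that $\nu\perp\mm$.
\end{enumerate}
\end{maintheorem}

In particular, if \eqref{eq:cd} holds at all intermediate points of a CD space
with some finite error, then it holds with no error. The CD assumption cannot be
dropped: the tripod satisfies the inequality with a finite error and branches
\cite[Example~2.4]{HanLiu}. On essentially non-branching $\CD(K,N)$ spaces with
$N<\infty$, interpolation is known to preserve absolute continuity
\cite{CavallettiMondino,Kell}. Theorem~\ref{thm:A} supplies the converse, in every
dimension.

To obtain stable classes, it now suffices to exclude (ii) by a stable condition.
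Recall that a barycenter of $\mu_1,\dots,\mu_k$ with weights $\lambda_i>0$,
$\sum_i\lambda_i=1$, is a minimizer of
$\nu\mapsto\sum_i\lambda_iW_2^2(\nu,\mu_i)$ on $\Pp(X)$ \cite{AguehCarlier}.

\begin{definition}\label{def:class}
A \emph{gauge} is any sequence $\Theta=(\Theta_R)_{R\in\mathbb N}$ of continuous
functions $\R\to\R$. The class $\cC(K,\Theta)$ consists of the pointed
$\CD(K,\infty)$ spaces with the following property. For every $R$, any three
measures $\mu_1,\mu_2,\mu_3\in\Dom$ concentrated on the open ball $B_R(o)$, with
any weights, have a barycenter $\nu$ such that
\begin{equation}\label{eq:gauge}
 \Ent(\nu)\le\Theta_R\Big(\sum_{i=1}^3\lambda_i\Ent(\mu_i)\Big).
\end{equation}
\end{definition}

For comparison, $\BCD_\delta(K,\infty)$ requires every finite weighted family in
$\Dom$ to have a barycenter $\nu$ with
\begin{equation}\label{eq:bcd}
 \Ent(\nu)\le\sum_i\lambda_i\Ent(\mu_i)
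 -\frac K2\sum_i\lambda_iW_2^2(\nu,\mu_i)+\delta .
\end{equation}

\begin{maintheorem}\label{thm:B}
Let $K\in\R$ and let $\Theta$ be any gauge.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item Every space in $\cC(K,\Theta)$ is strong $\CD(K,\infty)$ and essentially
non-branching.
\item The class $\cC(K,\Theta)$ is closed under pmG convergence.
\item Suppose that $\delta\ge0$ and $\Theta_R(s)\ge s+\delta+K^-R^2/2$ for all
$R,s$. Then $\cC(K,\Theta)$ contains every $\RCD(K,\infty)$ space and every
$\CD(K,\infty)$ space that satisfies $\BCD_\delta(K,\infty)$.
\item Every connected complete reversible smooth Finsler manifold, with a smooth
positive measure and $\mathrm{Ric}_\infty\ge K$, belongs to $\cC(K,\Theta')$ for
a gauge of the form $\Theta'_R(s)=s+\delta_R$.
\end{enumerate}
\end{maintheorem}

This answers Ambrosio's question in the dimension-free setting. The classes
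increase with the gauge, and together they cover all the Finsler models. The
dependence of $\Theta'$ on the manifold is unavoidable, since smooth Minkowski
planes converge to $(\R^2,\|\cdot\|_\infty)$ \cite[Section~1]{HanLiu}. By (i) and
(iii), a CD space satisfying $\BCD_\delta(K,\infty)$ is essentially non-branching
for \emph{every} finite $\delta$.

The last theorem replaces the barycenter condition by a condition on the Cheeger
energy $\Ch(f)=\frac12\int|\mathrm Df|^2\d\mm$. Following Gigli
\cite{GigliDifferential}, we call $X$ \emph{infinitesimally strictly convex} if
\begin{equation}\label{eq:isc}
 \Ch(f+\varepsilon g)+\Ch(f-\varepsilon g)-2\Ch(f)=o(\varepsilon)
 \qquad\text{for all }f,g\in W^{1,2}(X,\dist,\mm).
\end{equation}
This holds, for example, if there is $S\ge1$ such that
\begin{equation}\label{eq:S}
 \Ch(f+g)+\Ch(f-g)\le2\Ch(f)+2S\Ch(g)
 \qquad\text{for all }f,g\in W^{1,2}(X,\dist,\mm).
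\end{equation}
For $S=1$, condition \eqref{eq:S} is infinitesimal Hilbertianity.

\begin{maintheorem}\label{thm:C}
Let $(X,\dist,\mm)$ be an infinitesimally strictly convex $\CD(K,\infty)$ space,
and let $\mu_0,\mu_1\in\Pp(X)$ be absolutely continuous.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item There is exactly one optimal coupling of $\mu_0$ and $\mu_1$, and it is
induced by a map.
\item There is exactly one regular optimal plan from $\mu_0$ to $\mu_1$. It is
concentrated on a non-branching set. If $\mu_0,\mu_1\in\Dom$, its marginals form
a CD geodesic.
\end{enumerate}
Moreover, for each $S\ge1$, the $\CD(K,\infty)$ spaces satisfying \eqref{eq:S}
form a class closed under pmG convergence.
\end{maintheorem}

For $N=\infty$, part (i) was proved by Gigli for non-branching spaces
\cite{GigliMaps} and by Rajala--Sturm for strong CD spaces, which include RCD
spaces \cite{RajalaSturm}. Here the assumption concerns only the first-order
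structure.

The three theorems pass through one property, which we call (DV): along a regular
plan, the velocity of a geodesic is determined by its position. If (DV) fails,
two different velocities let us halve the support of an intermediate point while
hardly changing the endpoints. Iterating this gives a singular intermediate point.
If (DV) holds, a step of Birkhoff curve shortening in $\Pp(X)$ does not move an
intermediate point to first order. It does lower the entropy to first order
whenever \eqref{eq:cd} fails, and a minimization argument turns this into a
contradiction.

\subsection*{Remaining questions}

Two points are not settled here. First, we do not know whether
$\BCD_\delta(K,\infty)$ with $\delta\ge\frac12\log2$ implies essential
non-branching on spaces that satisfy no CD condition. Second,
Theorem~\ref{thm:C} does not exclude additional optimal plans with singular
intermediate marginals. By Theorem~\ref{thm:A}, singular interpolation is the only
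thing that could prevent the spaces in Theorem~\ref{thm:C} from being essentially
non-branching.

\subsection*{Organization}

Section~\ref{sec:singular} introduces (DV) and constructs singular intermediate
points when it fails. Section~\ref{sec:convexity} derives convexity and
uniqueness from (DV) and proves Theorem~\ref{thm:A}. Theorems~\ref{thm:B}
and~\ref{thm:C} are proved in Sections~\ref{sec:stable} and~\ref{sec:strict}.

\section{Velocities and singular interpolation}\label{sec:singular}

\subsection{Entropy and calibrated pairs}

We use the following standard facts.
\begin{enumerate}[leftmargin=3em]
\item[(E1)] Let $B$ be a closed ball. For probability measures concentrated on
$B$, weak convergence is $W_2$-convergence, and $\Ent$ is lower semicontinuous
and at least $-\log\mm(B)$. If $\Ent(\rho\mm)\le C$ and $M>1$, then
$\int_{\{\rho>M\}}\rho\d\mm\le(C+\mm(B))/\log M$. Hence sublevel sets of $\Ent$
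are compact, and on them $\mu\mapsto\int g\d\mu$ is continuous for every bounded
Borel function $g$.
\item[(E2)] On a $\CD(K,\infty)$ space, the volume bound
\cite[Theorem~4.24]{Sturm} implies that $\Ent$ is lower semicontinuous on
$\Pp(X)$ and never equals $-\infty$ there. If a sequence of measures increases to
$\mu\in\Dom$, then its normalizations converge to $\mu$ in $W_2$ and in entropy.
\item[(R)] We have $\nu\in\cI_t(\mu_0,\mu_1)$ if and only if there is a measure
$\Sigma$ on triples $(x,z,y)$, with marginals $\mu_0,\nu,\mu_1$, whose
$(x,y)$-marginal is optimal and for which $\dist(x,z)=t\,\dist(x,y)$ and
$\dist(z,y)=(1-t)\dist(x,y)$ almost everywhere. The last three properties pass to
normalized restrictions of $\Sigma$.
\end{enumerate}

Let $\mu_0,\mu_1$ have bounded supports. By (R), one closed ball $B$ carries all
their intermediate points and contains the curves of all optimal plans between
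them. Kantorovich duality \cite[Theorem~5.10]{Villani} gives a bounded Lipschitz
function $\varphi_0$ with the following property. If
\[
 \varphi_r(x):=\inf_{y\in X}\Big\{\varphi_0(y)+\frac{\dist^2(x,y)}{2r}\Big\},
 \qquad 0<r\le1,
\]
then $\varphi_1(y)-\varphi_0(x)=\dist^2(x,y)/2$ almost everywhere for every
optimal coupling. Each $\varphi_r$ is bounded and Lipschitz, and
\begin{equation}\label{eq:hopf-lax}
 \varphi_{r'}(x')-\varphi_r(x)\le\frac{\dist^2(x,x')}{2(r'-r)}
 \qquad(0\le r<r'\le1).
\end{equation}
Let $\Gamma_{r,r'}$ be the closed set of pairs $(x,x')$ for which equality holds.
The triangle inequality and \eqref{eq:hopf-lax} give three properties.
\begin{enumerate}[leftmargin=3em]
\item[(C1)] If $(x,x')\in\Gamma_{r,r'}$ and $(x',x'')\in\Gamma_{r',r''}$, then
$(x,x'')\in\Gamma_{r,r''}$ and
\[
 \frac{\dist(x,x')}{r'-r}=\frac{\dist(x',x'')}{r''-r'}=\frac{\dist(x,x'')}{r''-r}.
\]
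\item[(C2)] A probability measure concentrated on $\Gamma_{0,1}$ is an optimal
coupling of its marginals.
\item[(C3)] For any optimal plan from $\mu_0$ to $\mu_1$, almost every $\gamma$
satisfies $(\gamma_r,\gamma_{r'})\in\Gamma_{r,r'}$ for all $r<r'$.
\end{enumerate}

\subsection{Deterministic velocities}

\begin{definition}
A regular optimal plan $\pi$ has \emph{deterministic velocity} if for every
bounded Lipschitz $V:X\to\R$ there is a Borel function $g$ on $X\times(0,1)$ with
\begin{equation}\label{eq:velocity}
 (V\circ\gamma)'(r)=g(\gamma_r,r)
 \qquad\text{for $\pi\otimes\cL^1$-almost every }(\gamma,r).
\end{equation}
The space has property (DV) if every regular optimal plan with endpoints in
$\Pb(X)$ has deterministic velocity.
\end{definition}

No curvature assumption is needed in the rest of this section. Given a plan
$\pi$ and $A\in L^1(\pi)$, write $\mu_r=(e_r)_\#\pi$ and
$\mu_r^A=(e_r)_\#(A\pi)$. We call $A$ a \emph{weight} if $A\ge0$ and
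$\int A\d\pi=1$.

\begin{lemma}[Choice of a time]\label{lem:time}
Let $\pi$ be a regular optimal plan with endpoints in $\Pb(X)$ that does not have
deterministic velocity. There are a bounded Lipschitz function $V$, a compact set
$T\subset(0,1)$, and a density point $t\in T$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item The derivative $\xi(\gamma):=(V\circ\gamma)'(t)$ exists $\pi$-almost
everywhere. Let $Q_x$ be its conditional law given $\gamma_t=x$. Then the set
$E:=\{x:Q_x\text{ is not a Dirac mass}\}$ satisfies $\mu_t(E)>0$.
\item For every $A\in L^1(\pi)$, we have $\|\mu_r^A-\mu_t^A\|\to0$ as $r\to t$
in $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $V$ for which \eqref{eq:velocity} has no solution. Let $g(\gamma_r,r)$ be
the conditional expectation of $(V\circ\gamma)'(r)$ given $(\gamma_r,r)$, under
$\pi\otimes\cL^1$. For almost every $r$, the derivative exists $\pi$-almost
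everywhere and $g(\gamma_r,r)$ is its conditional expectation given $\gamma_r$.
Since \eqref{eq:velocity} fails, (i) holds for all $t$ in a set $T_0$ of positive
measure.

Let $(A_k)$ be dense in $L^1(\pi)$. The density of $\mu_r^{A_k}$ is a Borel
function of $r$ with values in the separable space $L^1(\mm)$. Indeed, its
distance to any fixed element is lower semicontinuous in $r$. By Lusin's theorem,
all these functions are continuous on a compact set $T\subset T_0$ of positive
measure. Since $\|\mu_r^A-\mu_r^{A_k}\|\le\|A-A_k\|_{L^1(\pi)}$, property (ii)
holds at every $t\in T$. Take a density point of $T$.
\end{proof}

We keep this notation. Let $I\subset\R$ be an interval, and let $\sigma\ll\mu_t$
be a finite measure concentrated on $\{x:Q_x(I)>0\}$. Then
\begin{equation}\label{eq:weight}
 A(\gamma):=\frac{\mathrm d\sigma}{\mathrm d\mu_t}(\gamma_t)\,
 \frac{\one_I(\xi(\gamma))}{Q_{\gamma_t}(I)}
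\end{equation}
vanishes outside $\{\xi\in I\}$ and satisfies $\mu_t^A=\sigma$.

\subsection{Construction of a singular intermediate point}

Cut a measure into thin slabs along the level sets of $V$, and keep every second
slab. With two different velocities, the remaining mass can spread over both the
slabs and the gaps in a short time, forwards as well as backwards.

\begin{lemma}[Halving]\label{lem:halving}
Let $\sigma\ll\mu_t|_E$ be a probability measure and let $0<\varepsilon<1$. For
all sufficiently small $h>0$ with $t\pm h\in T$, there are a compact set $S$ and
a weight $A$ such that
\[
 0<\sigma(S)\le\frac23,\qquad
 \mu_t^A=\frac{\sigma|_S}{\sigma(S)},\qquad
 \|\mu_{t\pm h}^A-\sigma\|\le\varepsilon .
\]
\end{lemma}

\begin{proof}
Put $\eta=\varepsilon/15$. For $x\in E$, the support of $Q_x$ contains two points.
Approximating them by rationals, we find $a<b$ in $\mathbb Q$ such that $Q_x$
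charges both open intervals of radius $\eta(b-a)$ centered at $a$ and $b$. Hence
there are finitely many disjoint compact sets $C_j$, with
$\sum_j\sigma(C_j)\ge1-\eta$, on each of which one pair $a_j<b_j$ works. Put
$\Delta_j=b_j-a_j$ and $\sigma_j=\sigma|_{C_j}$. Formula \eqref{eq:weight} gives
nonnegative $A_j^-,A_j^+\in L^1(\pi)$ such that
\[
 \mu_t^{A_j^\pm}=\sigma_j,\qquad
 |\xi-a_j|<\eta\Delta_j\ \text{ on }\{A_j^->0\},\qquad
 |\xi-b_j|<\eta\Delta_j\ \text{ on }\{A_j^+>0\}.
\]
These objects do not depend on $h$.

For $h>0$ and $\theta_j\in\R$, consider the compact set
\[
 S_j:=\big\{x\in C_j:V(x)\in\theta_j+h\Delta_j\big([3\eta,1-3\eta]+2\Z\big)\big\}.
\]
Averaging over one period, we can choose $\theta_j$ so that
$\sigma(S_j)\ge\frac12(1-6\eta)\sigma(C_j)$. Put
\[
 S=\bigcup_jS_j,\qquad s=2\sigma(S)\ge1-7\eta,\qquad
 \widetilde A(\gamma)=\sum_j\one_{S_j}(\gamma_t)(A_j^-+A_j^+)(\gamma).
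\]
Then $\mu_t^{\widetilde A}=2\sigma|_S$.

Let $u\in\{-h,h\}$, and let $G_j$ be the set of curves with
$|V(\gamma_{t+u})-V(\gamma_t)-u\xi(\gamma)|\le\eta h\Delta_j$. By the definition
of $\xi$, the complement of $G_j$ has $(A_j^-+A_j^+)\pi$-measure $o(1)$ as
$h\to0$. Let $\gamma\in G_j$ and $\gamma_t\in S_j$. If $A_j^-(\gamma)>0$, then
$\gamma_{t+u}$ lies in
\[
 U_j:=\big\{x:V(x)\in\theta_j+ua_j+h\Delta_j\big((0,1)+2\Z\big)\big\}.
\]
If $A_j^+(\gamma)>0$, then $\gamma_{t+u}\notin U_j$, because
$ub_j=ua_j\pm h\Delta_j$. Therefore, up to a measure of mass $o(1)$,
\[
 \mu_{t+u}^{\widetilde A}\le\sum_j\Big(\mu_{t+u}^{A_j^-}\big|_{U_j}
 +\mu_{t+u}^{A_j^+}\big|_{X\setminus U_j}\Big).
\]
By Lemma~\ref{lem:time}(ii), the right-hand side differs by $o(1)$ in total
variation from $\sum_j\sigma_j\le\sigma$. Thus
$(\mu_{t+u}^{\widetilde A}-\sigma)^+$ has mass $o(1)$. It follows that
$s\le1+o(1)$ and $\|\mu_{t+u}^{\widetilde A}-\sigma\|\le7\eta+o(1)$. For small
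$h$, the set $S$ and the weight $A=\widetilde A/s$ have the required properties.
\end{proof}

\begin{proposition}\label{prop:singular}
If a metric measure space does not have property \textup{(DV)}, then two measures
in $\Pb(X)$ have an intermediate point that is singular with respect to $\mm$.
\end{proposition}

\begin{proof}
Take $\pi,V,T,t,E$ as in Lemma~\ref{lem:time}, and the sets $\Gamma_{r,r'}$
associated with the endpoints of $\pi$.

\textbf{Step 1. A transport defect.}
For probability measures $\alpha,\beta$ and $r<r'$, put
\[
 \Def_{r,r'}(\alpha,\beta):=\min\big\{q(X^2\setminus\Gamma_{r,r'}):
 q\text{ is a coupling of }\alpha\text{ and }\beta\big\}.
\]
Since $\Gamma_{r,r'}$ is closed, the minimum is attained and is weakly lower
semicontinuous in $(\alpha,\beta)$. By gluing, it is $1$-Lipschitz in each
argument for the total variation norm. Gluing and (C1) also give
\[
 \Def_{r,r''}(\alpha,\beta')\le\Def_{r,r'}(\alpha,\beta)+\Def_{r',r''}(\beta,\beta').
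\]
By (C3), $\Def_{r,r'}(\mu_r^A,\mu_{r'}^A)=0$ for every weight $A$.

\textbf{Step 2. Iteration.}
Choose a compact set $S_0\subset E$ with $\mu_t(S_0)>0$ on which the density of
$\mu_t$ is positive. Let $A_0=\one_{S_0}(\gamma_t)/\mu_t(S_0)$, and put
$\nu_0=\mu_0^{A_0}$ and $\nu_1=\mu_1^{A_0}$. These two measures belong to
$\Pb(X)$. Set $r_0^-=0$, $r_0^+=1$, and $\varepsilon_k=2^{-k}/8$.

Suppose that a compact set $S_{k-1}$ and a weight $A_{k-1}$ have been chosen,
with $\sigma_{k-1}:=\mu_t^{A_{k-1}}$ equal to the normalized restriction of
$\mu_t$ to $S_{k-1}$. Since $t$ is a density point of $T$, there are arbitrarily
small $h_k>0$ such that both times $r_k^\pm=t\pm h_k$ lie in $T$. Take $h_k$ so
small that $r_{k-1}^-<r_k^-$ and $r_k^+<r_{k-1}^+$, that
$\|\mu^{A_{k-1}}_{r_k^\pm}-\sigma_{k-1}\|\le\varepsilon_k$, and that
Lemma~\ref{lem:halving} applies to $\sigma_{k-1}$ and $\varepsilon_k$. The lemma
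gives a compact set $S_k$, which we may take inside $S_{k-1}$, and a weight $A_k$.
The measure $\sigma_k:=\mu_t^{A_k}$ is the normalized restriction of $\mu_t$ to
$S_k$, and
\[
 \mu_t(S_k)\le\tfrac23\mu_t(S_{k-1}),\qquad
 \big\|\mu^{A_k}_{r_k^\pm}-\mu^{A_{k-1}}_{r_k^\pm}\big\|\le2\varepsilon_k .
\]
By Step~1,
\[
 \Def_{t,r_k^+}\big(\sigma_k,\mu^{A_k}_{r_k^+}\big)=0,\qquad
 \Def_{r_k^+,r_{k-1}^+}\big(\mu^{A_k}_{r_k^+},\mu^{A_{k-1}}_{r_{k-1}^+}\big)
 \le2\varepsilon_k .
\]
Summing these estimates, and arguing in the same way before time $t$, we get
\begin{equation}\label{eq:defects}
 \Def_{0,t}(\nu_0,\sigma_k)\le\tfrac14,\qquad
 \Def_{t,1}(\sigma_k,\nu_1)\le\tfrac14\qquad\text{for every }k.
\end{equation}

\textbf{Step 3. The limit.}
A subsequence of $(\sigma_k)$ converges weakly to a probability measure
$\sigma_\infty$ concentrated on $\bigcap_kS_k$. This set is $\mu_t$-null and lies
in $S_0$, so it is $\mm$-null. By lower semicontinuity, \eqref{eq:defects} holds
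for $\sigma_\infty$. Glue the two minimizing couplings along $\sigma_\infty$. The
resulting measure gives mass at least $\frac12$ to the triples with
$(x,z)\in\Gamma_{0,t}$ and $(z,y)\in\Gamma_{t,1}$. Restrict it to these triples
and normalize. The outer marginals are at most $2\nu_0$ and $2\nu_1$, so they
belong to $\Pb(X)$. The middle marginal is singular. By (C1), (C2), and (R), it is
an intermediate point of the outer marginals.
\end{proof}

\section{Entropy convexity and essential non-branching}\label{sec:convexity}

\subsection{The inequality at absolutely continuous intermediate points}

The idea of minimizing a functional over intermediate points comes from Sturm and
Rajala \cite{Rajala}. Property (DV) allows us to add a penalty that forces the
minimizer towards any prescribed intermediate point of finite entropy.

\begin{theorem}\label{thm:convexity}
Let $X$ be a $\CD(K,\infty)$ space with property \textup{(DV)}, and let
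$\mu_0,\mu_1\in\Dom$ and $0<t<1$. Then every absolutely continuous
$\bar\nu\in\cI_t(\mu_0,\mu_1)$ satisfies $\Ent(\bar\nu)\le E_t(\mu_0,\mu_1)$.
\end{theorem}

\begin{proof}
Until Step~4, assume that $\mu_0,\mu_1\in\Pb(X)$. Let $B$ be the ball from
Section~\ref{sec:singular}, and write $W=W_2(\mu_0,\mu_1)$ and
$E_t=E_t(\mu_0,\mu_1)$.

\textbf{Step 1. A common velocity.}
Let $\mathcal A$ be the set of regular optimal plans from $\mu_0$ to $\mu_1$. It
is nonempty by the CD condition, and it is closed under countable convex
combinations. For $\pi\in\mathcal A$, let $\lambda_\pi$ be the law of
$(\gamma_r,r)$ under $\pi\otimes\cL^1$. Then $\lambda_\pi\ll\mm|_B\otimes\cL^1$.
Choose a sequence in $\mathcal A$ for which the union of the sets where the
densities of $\lambda_\pi$ are positive has maximal measure. A convex combination
of this sequence with positive coefficients is a plan $\pi_*\in\mathcal A$ such
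that $\lambda_\pi\ll\lambda_{\pi_*}$ for all $\pi\in\mathcal A$.

Given a bounded Lipschitz function $V$, let $g$ be a bounded solution of
\eqref{eq:velocity} for $\pi_*$. For $\pi\in\mathcal A$, property (DV) gives a
solution for $(\pi+\pi_*)/2$. It agrees with $g$ almost everywhere for
$\lambda_{\pi_*}$, hence for $\lambda_\pi$. So the same $g$ works for every plan
in $\mathcal A$. In particular, every geodesic $(\eta_r)$ from $\mu_0$ to $\mu_1$
made of measures with finite entropy satisfies
\begin{equation}\label{eq:continuity}
 \int V\d\eta_b-\int V\d\eta_a=\int_a^b\!\!\int g(\cdot,r)\d\eta_r\d r .
\end{equation}

Choose $1$-Lipschitz functions $V_j:X\to[-1,1]$ such that
\[
 \Psi(\alpha,\beta):=\sum_{j\ge1}2^{-j}\Big|\int V_j\d(\alpha-\beta)\Big|
\]
metrizes weak convergence, and let $g_j$ correspond to $V_j$. Call $t\in(0,1)$
\emph{good} if it is a Lebesgue point of every map
$r\mapsto g_j(\cdot,r)\in L^1(\mm|_B)$. Almost every time is good.

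\textbf{Step 2. Curve shortening.}
Let $t$ be good and let $\nu\in\cI_t(\mu_0,\mu_1)$ have finite entropy. We
construct $\nu_s\in\cI_t(\mu_0,\mu_1)$, for $0<s<1$, such that
\begin{equation}\label{eq:shortening}
 \Ent(\nu_s)\le(1-s)\Ent(\nu)+sE_t,\qquad
 \Psi(\nu_s,\nu)=o(s)\quad\text{as }s\downarrow0 .
\end{equation}
Let $(\eta_r)$ consist of a CD geodesic from $\mu_0$ to $\nu$ on $[0,t]$,
followed by a CD geodesic from $\nu$ to $\mu_1$ on $[t,1]$. Put $a=t-st$ and
$b=t+s(1-t)$, so that $b-a=s$ and $(1-t)a+tb=t$. Obtain $(\eta_r^s)$ from
$(\eta_r)$ by replacing the part on $[a,b]$ with a CD geodesic from $\eta_a$ to
$\eta_b$. Both curves are geodesics from $\mu_0$ to $\mu_1$, and their entropies
are bounded independently of $r$ and $s$. Set $\nu_s=\eta_t^s$. Then
\begin{align*}
 \Ent(\eta_a)&\le(1-s)\Ent(\nu)+s\Ent(\mu_0)-\tfrac K2s(1-s)t^2W^2,\\
 \Ent(\eta_b)&\le(1-s)\Ent(\nu)+s\Ent(\mu_1)-\tfrac K2s(1-s)(1-t)^2W^2,\\
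 \Ent(\nu_s)&\le(1-t)\Ent(\eta_a)+t\Ent(\eta_b)-\tfrac K2t(1-t)s^2W^2 .
\end{align*}
Substitution gives the first assertion in \eqref{eq:shortening}.

For the second, fix $j$. Since $\eta_a^s=\eta_a$, formula \eqref{eq:continuity}
gives
\begin{equation}\label{eq:difference}
 \int V_j\d(\nu_s-\nu)=\int_{t-st}^t\int g_j(\cdot,r)\d(\eta_r^s-\eta_r)\d r .
\end{equation}
By (E1) and the entropy bound, there is $C$ such that, for all $M>1$,
\[
 \int|g_j(\cdot,r)-g_j(\cdot,t)|\d(\eta_r^s+\eta_r)
 \le2M\|g_j(\cdot,r)-g_j(\cdot,t)\|_{L^1(\mm|_B)}+\frac C{\log M}.
\]
As $t$ is good and $M$ is arbitrary, replacing $g_j(\cdot,r)$ by $g_j(\cdot,t)$
changes \eqref{eq:difference} by $o(s)$. For $r\in[a,t]$, both $\eta_r^s$ and
$\eta_r$ lie within $W_2$-distance $2sW$ of $\nu$. By (E1),
$\int g_j(\cdot,t)\d(\eta_r^s-\eta_r)\to0$ uniformly for such $r$. Thus
\eqref{eq:difference} is $o(s)$. Its absolute value is also at most $2sW$ for
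every $j$, so dominated convergence gives $\Psi(\nu_s,\nu)=o(s)$.

\textbf{Step 3. Penalization.}
Let $t$ be good and let $\bar\nu\in\cI_t(\mu_0,\mu_1)$ have finite entropy. For
$\Lambda>0$, fact (E1) gives a minimizer $\nu^\Lambda$ of
$\Ent+\Lambda\Psi(\cdot,\bar\nu)$ on the closed set $\cI_t(\mu_0,\mu_1)$.
Comparing it with the measures of Step~2 yields
\[
 0\le s\big(E_t-\Ent(\nu^\Lambda)\big)+\Lambda\,o(s),
\]
so $\Ent(\nu^\Lambda)\le E_t$. Comparing it with $\bar\nu$ yields
$\Lambda\Psi(\nu^\Lambda,\bar\nu)\le\Ent(\bar\nu)+\log\mm(B)$. Hence
$\nu^\Lambda\to\bar\nu$ as $\Lambda\to\infty$, and $\Ent(\bar\nu)\le E_t$ by lower
semicontinuity.

\textbf{Step 4. The general case.}
If $t$ is not good, join $\bar\nu$ to $\mu_1$ by a CD geodesic on $[t,1]$. Its
point at time $t'$ has finite entropy and belongs to $\cI_{t'}(\mu_0,\mu_1)$.
Apply Step~3 at good times $t'\downarrow t$ and use lower semicontinuity.

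Finally, let $\mu_0,\mu_1,\bar\nu$ be as in the statement, and take $\Sigma$ from
(R). Restrict $\Sigma$ to the triples in a ball of radius $k$ at which all three
densities are at most $k$, and normalize. The new marginals belong to $\Pb(X)$, so
they satisfy the inequality. Let $k\to\infty$ and use (E2).
\end{proof}

\subsection{Uniqueness of regular plans}

The next proof adapts the mixing arguments of Gigli \cite{GigliMaps} and
Rajala--Sturm \cite{RajalaSturm}. We give it in full because
Theorem~\ref{thm:convexity} provides convexity only along regular plans.

\begin{theorem}\label{thm:uniqueness}
Let $X$ be a $\CD(K,\infty)$ space with property \textup{(DV)}, and let
$\mu_0,\mu_1\in\Pp(X)$ be absolutely continuous. There is exactly one regular
optimal plan $\pi$ from $\mu_0$ to $\mu_1$. For each $t\in[0,1]$, the map $e_t$ is
injective on a set of full $\pi$-measure. Moreover, $(e_0,e_1)_\#\pi$ is the only
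optimal coupling.
\end{theorem}

\begin{proof}
\textbf{Step 1. An estimate for mixtures.}
Let $\pi$ be a regular optimal plan with endpoints in $\Pb(X)$, whose densities
are at most $M$, and put $L=\diam B$. Let $0<w\le1$ and let $A\le1/w$ be a weight.
By Theorem~\ref{thm:convexity} and (E1),
\[
 -\log\mm(B)\le\Ent(\mu_r^A)\le\log(M/w)+K^-L^2/8 .
\]
Applied on subintervals, the same theorem shows that
$r\mapsto\Ent(\mu_r^A)+K^-L^2r^2/2$ is convex. This function is also lower
semicontinuous, so it is continuous on $[0,1]$. For two weights
$A_1,A_2\le1/w$, put
\[
 J(r):=\tfrac12\Ent(\mu_r^{A_1})+\tfrac12\Ent(\mu_r^{A_2})
 -\Ent\big(\tfrac12\mu_r^{A_1}+\tfrac12\mu_r^{A_2}\big).
\]
Then $J$ is continuous on $[0,1]$. By convexity and the bounds above, for
$0<\kappa<\frac12$ we have
\begin{equation}\label{eq:J}
 |J(r)-J(r')|\le C\big(1+\log(1/w)\big)|r-r'|\qquad(r,r'\in[\kappa,1-\kappa]),
\end{equation}
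where $C$ depends only on $\kappa,K,M,B$. Note that $J(r)=0$ if the two marginals
at time $r$ agree, and $J(r)=\log2$ if they are mutually singular.

\textbf{Step 2. Interior times.}
Let $P$ be the law of two curves $\gamma,\gamma'$ with law $\pi$ that have the
same position at time $t$ and are conditionally independent given that position.
The map $e_t$ is essentially injective if and only if $\gamma=\gamma'$ almost
surely.

Let $t\in(\kappa,1-\kappa)$. For distinct $r,r'\in[\kappa,1-\kappa]$, put
$N=\{\gamma_r=\gamma'_r,\ \gamma_{r'}\ne\gamma'_{r'}\}$, and suppose that
$P(N)>0$. Some finite Borel partition of $X$ separates $\gamma_{r'}$ from
$\gamma'_{r'}$ on at least half of the mass of $N$. Selecting each cell
independently with probability $\frac12$, we find a union $U$ of cells such that
\[
 N':=N\cap\{\gamma_{r'}\in U,\ \gamma'_{r'}\notin U\}
 \quad\text{satisfies}\quad w:=P(N')\ge P(N)/8 .
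\]
The two marginals of $P|_{N'}/w$ have the form $A_1\pi$ and $A_2\pi$, with weights
$A_i\le1/w$. For these weights, $J(r)=0$ and $J(r')=\log2$. By \eqref{eq:J},
\[
 P(N)\le8w\le8\exp\big(1-c/|r-r'|\big),\qquad c=C^{-1}\log2 .
\]
Given $u\in[\kappa,1-\kappa]$, divide the interval between $t$ and $u$ into $n$
equal parts. Since $\gamma_t=\gamma'_t$, summation gives
$P(\gamma_u\ne\gamma'_u)\le8ne^{1-cn}$, which tends to zero. As $\kappa$ can be
taken arbitrarily small and the curves are continuous, $\gamma=\gamma'$ almost
surely.

\textbf{Step 3. The endpoints.}
Let $t\in\{0,1\}$ and suppose that $P(\gamma\ne\gamma')>0$. Then there is a Borel
set $G$ of curves with $P(\gamma\in G,\gamma'\notin G)>0$. Restricting $P$ to this
event gives bounded weights $A_1,A_2$ such that $A_1\pi\perp A_2\pi$ and
$\mu_t^{A_1}=\mu_t^{A_2}$. By Step~2, the marginals at every interior time are
mutually singular. Thus $J=\log2$ on $(0,1)$ and $J(t)=0$, contradicting the
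continuity of $J$.

\textbf{Step 4. General endpoints.}
Any regular optimal plan is an increasing limit of restrictions whose normalized
endpoints lie in $\Pb(X)$. If its conditional laws given $\gamma_t$ were not
almost all Dirac masses, the same would be true of one of these restrictions.
Hence $e_t$ is essentially injective for every regular optimal plan. Applying this
with $t=0$ to the average of two regular optimal plans from $\mu_0$ to $\mu_1$
shows that they are equal.

Let $q$ be any optimal coupling, and let $U,U'\subset X$ be Borel sets. Split $q$
into its restrictions to $U\times U'$ and to the complement. Split these further
into countably many pieces whose normalized marginals belong to $\Pb(X)$. Join the
marginals of each piece by a CD geodesic, lift it to a plan, and sum with the
masses of the pieces. Each piece of $q$ is optimal, so the sum has the same cost
as $q$. It is therefore a regular optimal plan from $\mu_0$ to $\mu_1$. This
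proves that $\pi$ exists, and it also gives
$(e_0,e_1)_\#\pi(U\times U')\ge q(U\times U')$. Replacing $U$ or $U'$ by its
complement shows that equality holds. Hence $q=(e_0,e_1)_\#\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The alternatives exclude each other because a singular measure has infinite
entropy. Suppose that (ii) fails. Then (DV) holds by
Proposition~\ref{prop:singular}.

We claim that every intermediate point $\nu$ of two absolutely continuous measures
is absolutely continuous. Otherwise $\nu$ charges an $\mm$-null set. Restrict the
measure $\Sigma$ in (R) to the triples for which $z$ lies in this set, $x$ and $y$
lie in a large ball, and the two endpoint densities are at most a large constant.
The normalized restriction gives (ii), a contradiction.

Theorem~\ref{thm:convexity} now gives the strong CD condition. Every optimal plan
between absolutely continuous measures is regular, so
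Theorem~\ref{thm:uniqueness} gives the remaining assertions. Indeed, a set of
geodesics on which $e_0$ is injective is non-branching.
\end{proof}

\section{Stable classes and Finsler models}\label{sec:stable}

As observed in \cite[Section~2.5]{HanLiu}, any barycenter of measures concentrated
on $B_R(o)$ is concentrated on $\overline B_{2R}(o)$. Otherwise, moving the mass
outside this ball to $o$ would lower every transport cost.

\subsection{Essential non-branching and stability}

\begin{proof}[Proof of Theorem~\ref{thm:B}\textup{(i)}]
We use the device of Han and Liu \cite[Proposition~2.2]{HanLiu} of adding a
marginal with small weight. Let $\mu_0,\mu_1\in\Pb(X)$ and
$\nu\in\cI_t(\mu_0,\mu_1)$. Choose $R$ such that all three measures are
concentrated on $B_R(o)$. Since $\mm$ has full support, there are
$\zeta_j\in\Pb(X)$, concentrated on $B_R(o)$, with $W_2(\zeta_j,\nu)\to0$. Choose
$\varepsilon_j\downarrow0$ with $\varepsilon_j\Ent(\zeta_j)\to0$. Let $\nu_j$ be a
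barycenter of $\mu_0,\mu_1,\zeta_j$ with weights $(1-\varepsilon_j)(1-t)$,
$(1-\varepsilon_j)t$, $\varepsilon_j$ that satisfies \eqref{eq:gauge}.

The measure $\nu$ minimizes $(1-t)W_2^2(\cdot,\mu_0)+tW_2^2(\cdot,\mu_1)$.
Comparing $\nu_j$ with $\nu$ therefore gives
$W_2(\nu_j,\zeta_j)\le W_2(\nu,\zeta_j)$, so $\nu_j\to\nu$. By lower
semicontinuity,
\[
 \Ent(\nu)\le\Theta_R\big((1-t)\Ent(\mu_0)+t\Ent(\mu_1)\big)<\infty .
\]
This excludes alternative (ii) of Theorem~\ref{thm:A}.
\end{proof}

The stability proof follows \cite[Theorem~2.8]{HanLiu}, with the entropy bound
taking the place of properness.

\begin{proof}[Proof of Theorem~\ref{thm:B}\textup{(ii)}]
Let spaces $X_n\in\cC(K,\Theta)$ converge to $X$ inside $Z$. The limit is
$\CD(K,\infty)$. Write $\Ent_n$ for the entropy relative to $\mm_n$.

Every $\mu\in\Dom$ concentrated on $B_R(o)$ is the weak limit of measures $\mu^n$
concentrated on $B_R(o_n)$ with $\Ent_n(\mu^n)\to\Ent(\mu)$. Indeed, suppose first
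that $\mu=f\mm$, where $f\ge0$ is bounded and continuous on $Z$ and vanishes
outside a concentric ball of smaller radius. Then we can take
$\mu^n=f\mm_n/\int f\d\mm_n$. Such measures approximate the general one weakly and
in entropy, so a diagonal argument applies.

Approximate $\mu_1,\mu_2,\mu_3$ in this way, and let $\nu^n$ be barycenters of
$\mu_1^n,\mu_2^n,\mu_3^n$ satisfying \eqref{eq:gauge}. Their supports lie in a
fixed ball of $Z$, and their entropies are bounded above. Let $\chi:Z\to[0,1]$ be
continuous, with bounded support, and equal to $1$ near this ball. The finite
measures $\chi\mm_n$ converge weakly to $\chi\mm$, so they are tight and have
bounded mass. The estimate in (E1) then shows that $(\nu^n)$ is tight. Let $\nu$
be a subsequential limit. Relative entropy is jointly lower semicontinuous in the
measure and the reference measure. Hence $\nu$ is concentrated on $X$ and
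satisfies \eqref{eq:gauge}.

For $\eta\in\Pb(X)$, take approximations $\eta^n$ as above, with a suitable
radius. Passing to the limit in the minimality of $\nu^n$ gives
$\sum_i\lambda_iW_2^2(\nu,\mu_i)\le\sum_i\lambda_iW_2^2(\eta,\mu_i)$. Since
$\Pb(X)$ is dense in $\Pp(X)$, the measure $\nu$ is a barycenter.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}\textup{(iii)}]
For measures concentrated on $B_R(o)$, comparison with the Dirac mass at $o$ shows
that a barycenter satisfies $\sum_i\lambda_iW_2^2(\nu,\mu_i)\le R^2$. Thus
\eqref{eq:bcd} implies \eqref{eq:gauge}. On an $\RCD(K,\infty)$ space, every
finite weighted family in $\Dom$ has a barycenter, and it satisfies \eqref{eq:bcd}
with $\delta=0$ \cite[Theorems~1.3 and~1.4]{HanLiuZhu}.
\end{proof}

\subsection{Barycenters on Finsler manifolds}

Let $(M,F)$ be a connected complete reversible Finsler manifold of dimension $n$,
with $F$ smooth and strongly convex off the zero section. Let $\mm$ have a smooth
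positive density. By Ohta's theorem \cite{Ohta}, the bound
$\mathrm{Ric}_\infty\ge K$ implies $\CD(K,\infty)$. Since $M$ is proper,
barycenters exist. Theorem~\ref{thm:B}(iv) is therefore a consequence of the next
proposition. Its proof is a version of Mather's shortening lemma \cite{Mather};
see \cite{KimPass,Ma} for related estimates for Riemannian barycenters.

\begin{proposition}
For each $R$ there is $\delta_R<\infty$ such that every barycenter $\nu$ of three
measures $\mu_i\in\Dom$ concentrated on $B_R(o)$ satisfies
$\Ent(\nu)\le\sum_i\lambda_i\Ent(\mu_i)+\delta_R$.
\end{proposition}

\begin{proof}
Cover the compact set $\overline B_{2R}(o)$ by finitely many charts. Constants $C$
below depend only on $M,F,\mm,o,R$. The Lagrangian $F^2/2$ and the Hamiltonian
$(F^*)^2/2$ are locally $C^{1,1}$, also at the zero section.

For $x,y\in\overline B_{2R}(o)$, let $p$ be the initial momentum of a minimizing
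geodesic from $x$ to $y$, parametrized on $[0,1]$. Varying this geodesic linearly
in a chart over a short initial interval gives
\begin{equation}\label{eq:semiconcave}
 \tfrac12\dist^2(z,y)\le\tfrac12\dist^2(x,y)-p\cdot(z-x)+C|z-x|^2
 \qquad(|z-x|\le1/C).
\end{equation}
The endpoint $y$ is obtained from $(x,p)$ by the time-one Hamiltonian flow. It is
therefore a Lipschitz function of $(x,p)$ on bounded sets.

Glue optimal couplings from $\nu$ to the $\mu_i$ to obtain a measure $\Sigma$ on
points $(x,y_1,y_2,y_3)$. It minimizes $\int\sum_i\lambda_i\dist^2(x,y_i)$ among
all measures with these $y_i$-marginals. Hence, for two points
$(x,y_1,y_2,y_3)$ and $(x',y_1',y_2',y_3')$ of $\supp\Sigma$ and all $z,z'\in M$,
\begin{equation}\label{eq:swap}
\begin{split}
 \sum_i\lambda_i\big[\dist^2(x,y_i)+\dist^2(x',y_i')\big]
 \le{}&\lambda_1\big[\dist^2(z,y_1')+\dist^2(z',y_1)\big]\\
 &+\sum_{i\ne1}\lambda_i\big[\dist^2(z,y_i)+\dist^2(z',y_i')\big].
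\end{split}
\end{equation}
Otherwise the same exchange, performed on small neighborhoods of the two points,
would lower the cost.

Let $p_i$ and $p_i'$ be initial momenta from $x$ to $y_i$ and from $x'$ to $y_i'$.
Taking the two points equal and $z=z'$ shows that $x$ minimizes
$\sum_i\lambda_i\dist^2(\cdot,y_i)$. By \eqref{eq:semiconcave},
$\sum_i\lambda_ip_i=0$, and likewise $\sum_i\lambda_ip_i'=0$. Now let $x'$ be close
to $x$, and take $z'=x$ and $z=x+v$ in a chart. Inserting \eqref{eq:semiconcave}
into \eqref{eq:swap} gives
\[
 0\le\lambda_1(p_1-p_1')\cdot v+C\big(|v|^2+|x-x'|^2\big).
\]
Choose $|v|=|x-x'|$, or let $v\to0$ if $x=x'$. Optimizing the direction of $v$
gives $\lambda_1|p_1-p_1'|\le C|x-x'|$.

Thus $y_1=T_1(x)$ on $\supp\Sigma$, where $T_1$ is locally
$(C/\lambda_1)$-Lipschitz on $\supp\nu$ and $(T_1)_\#\nu=\mu_1=\rho_1\mm$. For a
Borel set $U\subset\supp\nu$, the area formula gives
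\[
 \nu(U)\le\mu_1(T_1(U))\le(C/\lambda_1)^n\int_U\rho_1\circ T_1\d\mm .
\]
Hence $\nu$ has a density bounded by $(C/\lambda_1)^n\rho_1\circ T_1$. Taking
logarithms and integrating against $\nu$, we obtain
$\Ent(\nu)\le\Ent(\mu_1)+n\log(C/\lambda_1)$. The same holds for $i=2,3$. Since
$-\sum_i\lambda_i\log\lambda_i\le\log3$, averaging proves the claim with
$\delta_R=n\log(3C)$.
\end{proof}

\section{Infinitesimally strictly convex spaces}\label{sec:strict}

We use three properties of the minimal weak upper gradient \cite{AGSCalculus}. It
is a seminorm in $f$ almost everywhere. For Lipschitz $f$, it is bounded almost
everywhere by the local Lipschitz constant. Finally, if $f$ is Lipschitz with
bounded support and $\pi$ is an optimal plan whose marginals have uniformly
bounded densities, then
\begin{equation}\label{eq:upper-gradient}
 \int|f(\gamma_1)-f(\gamma_0)|\d\pi
 \le\int\!\!\int_0^1|\mathrm Df|(\gamma_u)\,\ell(\gamma)\d u\d\pi,
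 \qquad\ell(\gamma):=\dist(\gamma_0,\gamma_1).
\end{equation}
We also use Rajala's theorem \cite[Theorem~1.3]{Rajala}; see
\cite[Section~4]{AGMR} and \cite{GigliNobili} for spaces not assumed to be
geodesic. On a $\CD(K,\infty)$ space, two probability measures with densities at
most $M$, supported in a set of diameter $L$, are joined by a geodesic whose
densities are at most $C(K,L)M$.

\begin{proposition}\label{prop:isc}
Every infinitesimally strictly convex $\CD(K,\infty)$ space has property
\textup{(DV)}.
\end{proposition}

\begin{proof}
Suppose not, and take $\pi,V,T,t,\xi$ from Lemma~\ref{lem:time}. Let $B$ and
$\varphi_r$ be associated with the endpoints of $\pi$, and put $L=\diam B$. For
some rational $c$, the set where $Q_x$ charges both $(-\infty,c)$ and $(c,\infty)$
has positive $\mu_t$-measure. Formula \eqref{eq:weight} then gives weights
$A^-,A^+$ with the same marginal $\sigma$ at time $t$ and with
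\begin{equation}\label{eq:gap}
 \int\xi A^+\d\pi>\int\xi A^-\d\pi .
\end{equation}
Choose $r_n\uparrow t$ in $T$, and put $h_n=t-r_n$.

\textbf{Step 1. An upper gradient inequality.}
Let $A\in\{A^-,A^+\}$, and let $f$ be Lipschitz with bounded support. We claim that
\begin{equation}\label{eq:first-order}
 \limsup_{n\to\infty}\frac1{h_n}\int f\d(\sigma-\mu_{r_n}^A)
 \le\frac12\int|\mathrm Df|^2\d\sigma+\frac12\int\ell^2A\d\pi .
\end{equation}
The coupling $q_n=(e_{r_n},e_t)_\#(A\pi)$ moves points by at most $Lh_n$. Let
$q_n'$ be its restriction to the pairs at which both marginal densities are at
most $M$, and let $\alpha_n$ and $\beta_n\le\sigma$ be the marginals of $q_n'$. By
Lemma~\ref{lem:time}(ii), the densities of $\mu_{r_n}^A$ converge in $L^1(\mm)$,
so they are uniformly integrable. Thus $q_n-q_n'$ has mass at most
$\varepsilon(M)$ for all $n$, where $\varepsilon(M)\to0$ as $M\to\infty$. Its
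contribution to the quotient in \eqref{eq:first-order} is at most
$\Lip(f)L\varepsilon(M)$.

Apply Rajala's theorem to the normalizations of $\alpha_n$ and $\beta_n$, and
restore the mass. We get a finite measure $\pi_n$ on geodesics from $\alpha_n$ to
$\beta_n$, whose marginals have densities at most $C(K,L)M$, and for which
\[
 \int\ell^2\d\pi_n\le\int\dist^2\d q_n'\le h_n^2\int\ell^2A\d\pi .
\]
Put $\omega_n=\int_0^1(e_u)_\#\pi_n\d u$. By \eqref{eq:upper-gradient} and Young's
inequality,
\[
 \frac1{h_n}\int f\d(\beta_n-\alpha_n)
 \le\frac12\int|\mathrm Df|^2\d\omega_n+\frac12\int\ell^2A\d\pi .
\]
The measures $\omega_n-\beta_n$ tend to zero against bounded Lipschitz functions.
Their densities are uniformly bounded, so they also tend to zero against functions
in $L^1(\mm)$. Hence
$\limsup_n\int|\mathrm Df|^2\d\omega_n\le\int|\mathrm Df|^2\d\sigma$. Letting
$M\to\infty$ proves \eqref{eq:first-order}.

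\textbf{Step 2. Variation of the potential.}
We use the argument by horizontal and vertical derivatives from
\cite{AGSRCD,GigliDifferential}. Multiply $\varphi_t$ and $V$ by a Lipschitz cutoff
with bounded support that equals $1$ near $B$, and call the results $\varphi$ and
$V$. By (C3) and \eqref{eq:hopf-lax}, for $\pi$-almost every $\gamma$ we have
\[
 \varphi_1(\gamma_1)-\frac{\dist^2(x,\gamma_1)}{2(1-t)}\le\varphi_t(x)
 \le\varphi_0(\gamma_0)+\frac{\dist^2(x,\gamma_0)}{2t}\qquad(x\in X),
\]
with equality on both sides at $x=\gamma_t$. Since $\mu_t\ll\mm$, it follows that
\[
 |\mathrm D\varphi|(\gamma_t)\le\ell(\gamma),\qquad
 \frac{\varphi(\gamma_t)-\varphi(\gamma_{r_n})}{h_n}
 \ge\frac{t+r_n}{2t}\,\ell(\gamma)^2 .
\]
Apply \eqref{eq:first-order} to $f=\varphi+\varepsilon V$, where
$\varepsilon\in\R$. By dominated convergence, its left-hand side is at least
$\int(\ell^2+\varepsilon\xi)A\d\pi$. Therefore
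\[
 \varepsilon\int\xi A\d\pi
 \le\frac12\int\big(|\mathrm D(\varphi+\varepsilon V)|^2-|\mathrm D\varphi|^2\big)\d\sigma .
\]
For $0<\varepsilon\le1$, add this inequality for $(A^+,\varepsilon)$ and for
$(A^-,-\varepsilon)$. We obtain
\[
 \int\xi(A^+-A^-)\d\pi\le\frac12\int
 \frac{|\mathrm D(\varphi+\varepsilon V)|^2+|\mathrm D(\varphi-\varepsilon V)|^2
 -2|\mathrm D\varphi|^2}{\varepsilon}\d\sigma .
\]
The integrand on the right is nonnegative and uniformly bounded. By
\eqref{eq:isc}, it tends to zero in $L^1(\mm)$ as $\varepsilon\downarrow0$. Since
$\sigma\ll\mm$, the right-hand side tends to zero, contradicting \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Parts (i) and (ii) follow from Proposition~\ref{prop:isc} and
Theorems~\ref{thm:convexity} and~\ref{thm:uniqueness}.

Let $\CD(K,\infty)$ spaces $X_n$ satisfying \eqref{eq:S} converge to $X$. Their
Cheeger energies converge in the sense of Mosco \cite[Theorem~6.8]{GMS}. This
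means that the energies are lower semicontinuous along $L^2$-weakly convergent
sequences, and that every $f\in L^2(\mm)$ is the $L^2$-strong limit of a sequence
$f_n$ with $\Ch_n(f_n)\to\Ch(f)$. Choose such sequences for
$f,g\in W^{1,2}(X,\dist,\mm)$. Then $f_n\pm g_n$ converges weakly to $f\pm g$, so
\[
 \Ch(f+g)+\Ch(f-g)\le\liminf_{n\to\infty}\big(2\Ch_n(f_n)+2S\Ch_n(g_n)\big)
 =2\Ch(f)+2S\Ch(g).\qedhere
\]
\end{proof}

\begin{example}
Let $1<p\le2$. The space $(\R^n,\|\cdot\|_p)$ with a nondegenerate Gaussian measure
is $\CD(0,\infty)$ \cite{Villani,Ohta}. It satisfies \eqref{eq:S} with
$S=1/(p-1)$, by the Ball--Carlen--Lieb inequality for the dual norm \cite{BCL}.
This constant does not depend on $n$. Hence Theorem~\ref{thm:C} applies to every
pmG limit of these spaces, including $\ell^p$ with a nondegenerate product
Gaussian measure.
\end{example}

\end{document}
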